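# Rough viscosity solutions with nonlinear, space-dependent gradient noise under sharp regularity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $du=F(t,x,Du,D^2u)\,dt+\sum_iH_i(x,Du)\,d\mathbf z^i$, where $F$ is degenerate elliptic and $\mathbf z$ is a geometric $p$-rough path. Caruana, Friz and Oberhauser proved that the solution depends continuously on $\mathbf z$ when $H$ is linear in $Du$ with $C^{\gamma+2}$ coefficients, $\gamma>p$. Under a structure condition on $F$ that covers all their examples, we prove this for nonlinear, nonconvex Hamiltonians of linear growth and of class $C^\gamma$, $\gamma>\max\{p,2\}$. For $p\ge2$ this threshold cannot be lowered. For Isaacs operators and Lipschitz data, the solution is a locally Lipschitz function of $\mathbf z$. Singular geometric equations are included, which gives a global level-set mean curvature flow with space-dependent white-in-time forcing.

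## 1. Introduction

We consider
$$du=F(t,x,Du,D^2u)\,dt+\sum_{i=1}^dH_i(x,Du)\,d\mathbf z^i\quad\text{on }[0,T]\times\mathbb R^n,\qquad u(0,\cdot)=u_0. \tag{1}$$
As in [3], solving (1) means extending the viscosity solution map continuously from regular signals to geometric $p$-rough paths.

### 1.1 Known results

**Noise linear in the gradient.** Caruana, Friz and Oberhauser [3, Theorem 1] treat $H_i=-V_i(x)\cdot Du$ for every $p$, with $V_i\in\mathrm{Lip}^{\gamma+2}$ and $\gamma>p$. Their flow transformation was developed further in [2, 6]. Friz, Lê and Zhang [8] removed the two extra derivatives for Bellman operators $F$ and $p<3$, using a stochastic control representation.

**Noise nonlinear in the gradient.** The Lions–Souganidis theory [12] covers $x$-independent $H$. For $x$-dependent $H$ the main results are the following.

- Friz, Gassiat, Lions and Souganidis [7] treat one signal and a Riemannian quadratic Hamiltonian. Seeger [15] treats a class of first-order equations.
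- Further results of Lions and Souganidis are reported in [7]; see also [16, §9] and [14, Appendix]. They concern one continuous signal or several Brownian signals, under global conditions on the derivatives of $H$ up to order three.
- Seeger [14] constructs solutions for several signals, $p<3$ and $H\in C_b^4$, assuming the comparison principle.
- Buckdahn, Keller, Ma and Zhang [2] obtain local classical solutions and a partial comparison principle. Their complete global theory requires $H$ to be affine in $Du$.
- Xu and Zhou [17] construct curvature flows with space-dependent white-in-time forcing, locally in time.

### 1.2 Assumptions

Fix $p\ge1$, $N=\lfloor p\rfloor$ and
$$\gamma>\max\{p,2\}.$$
Decreasing $\gamma$, we may assume that it is not an integer. We write $C^\gamma$ for the Hölder space of bounded functions with bounded derivatives, $\mathrm{BUC}$ for the bounded uniformly continuous functions, and $\langle\xi\rangle=(1+|\xi|^2)^{1/2}$.

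**Signals.** A *regular signal* is a continuous, piecewise $C^1$ path $z:[0,T]\to\mathbb R^d$ with $z_0=0$. Its iterated integrals are denoted by $\mathbf z^m_{s,t}$. The space $\mathcal G_p$ of geometric $p$-rough paths is the completion of the regular signals under
$$\varrho_p(\mathbf z,\tilde{\mathbf z})=\max_{1\le m\le N}\ \sup_{(t_j)}\Big(\sum_j\big|\mathbf z^m_{t_j,t_{j+1}}-\tilde{\mathbf z}^m_{t_j,t_{j+1}}\big|^{p/m}\Big)^{m/p}.$$

**Hamiltonians.** Let $\mathcal A=\mathbb R^n\times\{1/2<|\xi|<2\}$. We assume one of the following.

- **(A)** Each $H_i$ is in $C^\gamma(\mathbb R^n\times\{|\xi|<2\})$, and the functions $\lambda^{-1}H_i(x,\lambda\xi)$, $\lambda\ge1$, are bounded in $C^\gamma(\mathcal A)$. In this case put $\nu=1$.
- **(B)** Each $H_i$ is positively homogeneous of degree one in $\xi$ and is in $C^\gamma(\mathcal A)$. In this case put $\nu=0$.

For coefficients in $C^\gamma$, the function $a_i(x)\langle\xi\rangle+V_i(x)\cdot\xi+g_i(x)$ satisfies (A), and $a_i(x)|\xi|+V_i(x)\cdot\xi$ satisfies (B). No convexity, sign or commutation condition is imposed.

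**The operator $F(t,x,\xi,X)$.** In case (B), $F$ need only be defined for $\xi\neq0$. Sub- and supersolutions are then defined as usual through the envelopes $F^*$ and $F_*$.

- **(F1)** $F$ is nondecreasing in $X$, and is bounded when $(\xi,X)$ is bounded.
- **(F2)** In case (A), $F$ is uniformly continuous when $(\xi,X)$ is bounded. In case (B), $F$ is uniformly continuous when $(\xi,|\xi|^{-1},X)$ is bounded, and $F$ converges to some $F_0(t,x)$, uniformly in $(t,x)$, as $(\xi,X)\to0$.
- **(F3)** There is a nondecreasing concave $\omega:[0,\infty)\to[0,\infty)$ with $\omega(0+)=0$ such that
$$F(t,x,\xi,X)-F(t,y,\eta,Y)\le\omega(\mu\ell)$$
whenever $\ell>0$, $\ \mu\ge1+|\xi|+|\eta|$, $\ \min\{1,|x-y|\}\le\ell$, $\ |\xi-\eta|\le\ell(\nu+|\xi|+|\eta|)$, and
$$Xa\cdot a-Yb\cdot b\le\mu\big(\ell^{-1}|a-b|^2+\ell|a|^2+\ell|b|^2\big)\quad\text{for all }a,b\in\mathbb R^n.$$

Conditions like (F3) are classical; compare [4, (3.14)] and [1]. The main example is the Isaacs operator
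$$F=\sup_\alpha\inf_\beta\big\{\operatorname{tr}(\Sigma_{\alpha\beta}\Sigma_{\alpha\beta}^{\mathsf T}X)+c_{\alpha\beta}\big\}.$$
Suppose that, uniformly in $\alpha,\beta$, we have $|\Sigma|\le C$, $|c|\le C\langle\xi\rangle$, and
$$|\Sigma(t,x,\xi)-\Sigma(t,y,\eta)|\le C|x-y|+\frac{C|\xi-\eta|}{\nu+|\xi|+|\eta|},$$
$$|c(t,x,\xi)-c(t,y,\eta)|\le C(1+|\xi|+|\eta|)|x-y|+C|\xi-\eta|.$$
Then (F3) holds with **linear** $\omega$. Indeed, take for $a,b$ corresponding columns of $\Sigma(t,x,\xi)$ and $\Sigma(t,y,\eta)$. They are bounded and satisfy $|a-b|\le C\ell$, and the two values of $c$ differ by at most $C\mu\ell$.

This covers the linear, quasilinear, Bellman and Isaacs examples of [3, §4], where (F2) is also part of the comparison criterion. In case (B) it covers the mean curvature operator, for which $\Sigma=\mathrm{Id}-\xi\otimes\xi/|\xi|^2$.

### 1.3 Results

For a regular signal, a *solution* is a function in $\mathrm{BUC}([0,T]\times\mathbb R^n)$ that takes the initial value and solves (1) in the viscosity sense between the break points of $\dot z$.

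**Theorem 1.** *Assume (A) or (B), and (F1)–(F3). For every regular $z$ and every $u_0\in\mathrm{BUC}(\mathbb R^n)$, equation (1) has a unique solution $S(z,u_0)$. Moreover:*

1. *The map $z\mapsto S(z,u_0)$ has a unique continuous extension from $\mathcal G_p$ to $\mathrm{BUC}([0,T]\times\mathbb R^n)$ with the supremum norm. The extension is uniformly continuous on bounded sets.*
2. *For all $\mathbf z\in\mathcal G_p$, $\ \sup\big(S(\mathbf z,u_0)-S(\mathbf z,v_0)\big)\le\sup(u_0-v_0)$.*
3. *If $\mathbf z^k\to\mathbf z$ in $\mathcal G_p$, and $u_0^k\to u_0$ boundedly and locally uniformly, with all data in $\mathrm{BUC}$, then $S(\mathbf z^k,u^k_0)\to S(\mathbf z,u_0)$ locally uniformly.*
4. *If $\omega$ is linear and $u_0$ is bounded and Lipschitz, then for $\mathbf z,\tilde{\mathbf z}$ in any bounded subset of $\mathcal G_p$,*
$$|S(\mathbf z,u_0)(t,x)-S(\tilde{\mathbf z},u_0)(t,y)|\le C\big(|x-y|+\varrho_p(\mathbf z,\tilde{\mathbf z})\big).$$

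Weakly geometric rough paths are covered by increasing $p$ slightly.

**Corollary 2.** *Let $\gamma>2$, let $B$ be a Brownian motion in $\mathbb R^d$, and let $B^k$ be its piecewise linear interpolation with mesh $T/k$. Assume (A) or (B), and (F1)–(F3). Almost surely, for every $u_0\in\mathrm{BUC}$, the solutions $S(B^k,u_0)$ converge uniformly on $[0,T]\times\mathbb R^n$. If $\omega$ is linear and $u_0$ is Lipschitz, the error is $O(k^{-\beta})$ for every $\beta<\frac12-\frac1\gamma$.*

*In particular, for $a_i\in C^\gamma$ this solves*
$$du=|Du|\operatorname{div}\Big(\frac{Du}{|Du|}\Big)dt+\sum_ia_i(x)|Du|\circ dB^i \tag{2}$$
*for all times. For data equal to a negative constant outside a ball, the sets $\{u(t)>0\}$, $\{u(t)=0\}$ and $\{u(t)<0\}$ depend on $u_0$ only through the corresponding initial sets.*

**Proposition 3 (sharpness).** *If instead $1<\gamma<p$, part 1 of Theorem 1 fails, even for $n=d=2$, $F=0$, linear $H$, smooth $u_0$ and locally uniform convergence.*

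**What is new.** Compared with [3], the noise may be nonlinear in $Du$, two derivatives are saved when $p\ge2$, and the continuity is quantitative. Compared with [8], neither linearity of $H$, nor Bellman structure of $F$, nor $p<3$ is needed. Compared with the results for nonlinear $x$-dependent noise listed above, we allow several signals of arbitrary roughness and need only $C^{2+}$ Hamiltonians for Brownian noise. We also allow singularities at $Du=0$, so that the flow (2) is defined globally, past the formation of singularities.

**Limits of the result.** The paper [3] assumes an abstract invariant comparison property for $F$. Our (F3) covers the examples given there, but we do not claim that it follows from that property. We do not treat quadratic Hamiltonians as in [7], the endpoint $\gamma=p$, or intrinsic definitions of solution.

**Method.** Following Lions and Souganidis [12], we double the variables and penalize with a function adapted to the doubled Hamilton–Jacobi equation. Its characteristic vector fields are only $C^{\gamma-1}$, which in general is too rough to define a flow driven by $\mathbf z$. We therefore construct a *supersolution with upward jumps in time*.

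To reach time $t$ we follow the binary expansion of $t$. On an interval where the signal has size $\rho$, we use the Hamiltonian mollified at scale $\rho$. The Hessian then receives one error per scale, and these errors are summable because $\gamma>2$. The value receives one error $\rho^\gamma$ per dyadic interval, and these are summable because $\gamma>p$. The second summation is in the spirit of Lyons [13] and Davie [5].

Below, $C$ and the constants implicit in $O(\cdot)$ and $\asymp$ depend only on $n,d,p,\gamma,H,F$, unless stated otherwise. We write $H\dot z=\sum_iH_i\dot z^i$.

## 2. Admissible penalizations

For $0<\varepsilon\le1$ and $h=x-y$, put
$$\psi=\psi_\varepsilon(h)=\varepsilon+\frac{\cosh|h|-1}{\varepsilon},\qquad \ell=\min\{1,\varepsilon+|h|\},\qquad\mu=\frac\psi\ell .$$
For $|h|\le1$ we have $\ell\asymp\varepsilon+|h|$ and $\psi\asymp\ell^2/\varepsilon$. For $|h|\ge1$ we have $\ell=1$ and $\psi\asymp e^{|h|}/\varepsilon$. Hence, uniformly in $\varepsilon$,
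$$\psi\ge\varepsilon+\frac{|h|^2}{2\varepsilon},\qquad \mu\asymp1+|D\psi|,\qquad |D^k\psi|\le C\psi\ell^{-k}\quad(k\le3). \tag{3}$$
In particular, moving $h$ by at most $\vartheta\ell$, with $\vartheta\le1/2$, changes $\ell$ and $\psi$ by factors $1+O(\vartheta)$.

Let $\partial_1=D_x+D_y$ and $\partial_2=D_x$. These are the derivatives in the coordinates $(y,h)$. For $\Phi\in C^2(\mathbb R^{2n})$, not necessarily bounded, define
$$[\Phi]=\max_{j+k\le2}\ \sup_{x,y}\ \psi^{-1}\ell^k\,|\partial_1^j\partial_2^k\Phi| .$$
Then $[\psi]\le C$. We call $\Phi$ *admissible* if $[\Phi-\psi]\le\theta$, where $\theta\in(0,1/2]$ is fixed as follows.

Write $\xi=D_x\Phi$ and $\eta=-D_y\Phi$. For admissible $\Phi$ we have $|\xi-D\psi|\le\theta\mu$ and $|\xi-\eta|\le\theta\mu\ell$. By (3), we can choose $\theta$ independent of $\varepsilon$ so that admissibility implies
$$\tfrac12\psi\le\Phi\le2\psi,\qquad C_0^{-1}\mu\le\langle\xi\rangle,\langle\eta\rangle\le C_0\mu,\qquad|\xi-\eta|\le\mu\ell, \tag{4}$$
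$$\big|D^2\Phi\,(a,b)\cdot(a,b)\big|\le C\mu\big(\ell^{-1}|a-b|^2+\ell|b|^2\big). \tag{5}$$
We also fix $\delta>0$, independent of $\varepsilon$, with $\delta[\psi]\le\theta/2$.

A *clock* is a continuous function $\tau$ with $\tau(t)-\tau(s)\ge t-s$ for $s\le t$. A pair of regular signals $(z,\tilde z)$ is *$\varepsilon$-controlled* by $\tau$ if, for all $s\le t$ and $1\le m\le N$,
$$\max\big\{|\mathbf z^m_{s,t}|,\ |\tilde{\mathbf z}^m_{s,t}|,\ \varepsilon^{-1}|\mathbf z^m_{s,t}-\tilde{\mathbf z}^m_{s,t}|\big\}\le(\tau(t)-\tau(s))^{m/p}.$$

The next proposition is the core of the paper.

**Proposition 4.** *Assume (A). For every $\Lambda\ge0$ there is $\rho_0>0$, independent of $\varepsilon$, the signals and the clock, with the following property. Let $(z,\tilde z)$ be $\varepsilon$-controlled by $\tau$, and let $\tau(t)-\tau(s)\le\rho_0^p$. Then there are a finite partition of $[s,t]$ and a function $\Phi(r,x,y)$ such that:*

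1. *on each piece, up to its endpoints, $z$ and $\tilde z$ are $C^1$, $\Phi$ is $C^{1,2}$, and $\Phi(r,\cdot)$ is admissible;*
2. *$\Phi(s,\cdot)=\psi$, and $\Phi(r-,\cdot)\le\Phi(r+,\cdot)$ at interior partition points;*
3. *on each piece,*
$$\partial_r\Phi\ge H(x,D_x\Phi)\dot z-H(y,-D_y\Phi)\dot{\tilde z}+\Lambda\psi. \tag{6}$$

## 3. Proof of Proposition 4

Throughout this section (A) holds, $(z,\tilde z)$ is $\varepsilon$-controlled by $\tau$, and $\kappa=\min\{1,\gamma-2\}>0$.

### 3.1 Mollification

Put
$$|G|_k=\max_{|\alpha|+|\beta|\le k}\ \sup\ \langle\xi\rangle^{|\beta|-1}|\partial_x^\alpha\partial_\xi^\beta G|.$$
There are smooth Hamiltonians $H^\rho$, $0<\rho\le1$, such that for $k\ge0$ and $\rho/2\le\rho'\le\rho$,
$$|H^\rho|_k\le C_k\rho^{-(k-\gamma)_+},\qquad|H^\rho-H^{\rho'}|_k\le C_k\rho^{\gamma-k},\qquad|H^\rho-H|_0\le C\rho^\gamma. \tag{7}$$

To construct them, take $\chi_0\in C_c^\infty(\{|\xi|<2\})$ equal to $1$ near $\{|\xi|\le1\}$. For $j\ge1$ let $\chi_j(\xi)=\chi_0(\xi)-\chi_0(2\xi)$. By (A), the functions $g_j=2^{-j}\chi_j(\xi)H(x,2^j\xi)$ are bounded in $C^\gamma(\mathbb R^{2n})$, and $H=\sum_{j\ge0}2^jg_j(x,2^{-j}\xi)$.

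Let $\varphi$ be a smooth kernel supported in the ball of radius $1/4$, with integral one and vanishing moments of orders $1,\dots,\lfloor\gamma\rfloor$. With $\varphi_\rho=\rho^{-2n}\varphi(\cdot/\rho)$, set
$$H^\rho(x,\xi)=\sum_{j\ge0}2^j(g_j*\varphi_\rho)(x,2^{-j}\xi).$$
The $j$-th term is supported where $\langle\xi\rangle\asymp2^j$. Thus (7) follows from the usual mollification estimates in $C^\gamma$.

### 3.2 An estimate for ordinary differential equations

We use the following form of Lyons' continuity theorem [13], [10, Theorems 10.14 and 10.26].

> Suppose that $(z,\tilde z)$ is $\varepsilon$-controlled and $\tau(t)-\tau(s)\le1$. Let $\mathcal V,\tilde{\mathcal V}$ be families of vector fields with $C^{N+1}$ norms at most $A$. Then the solutions of $\dot Q=\mathcal V(Q)\dot z$ and $\dot{\tilde Q}=\tilde{\mathcal V}(\tilde Q)\dot{\tilde z}$ with $Q_s=\tilde Q_s=0$ satisfy, on $[s,t]$,
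> $$|Q|+|\tilde Q|\le C_A,\qquad|Q-\tilde Q|\le C_A\big(\|\mathcal V-\tilde{\mathcal V}\|_{C^{N+1}}+\varepsilon\big).$$

For a smooth function $f$ on $\mathbb R^{2n}$, put
$$\|f\|_\rho=\|f\|_\infty+\max_{1\le k\le N+2}\rho^{k-1}\|D^kf\|_\infty.$$

**Lemma 5.** *Let $\tau(t)-\tau(s)\le\rho^p$. Let $W=(W_i)$ be vector fields and $f=(f_i)$ functions on $\mathbb R^{2n}$ with*
$$\|W\|_\rho+\rho^{1-\kappa}\|DW\|_\rho+\|f\|_\rho\le A.$$
*Let $w_r$ solve $\dot w_r=W(w_r)\dot z_r$ with $w_s=w$. Put $J_r=\partial w_r/\partial w$ and*
$$Q_r=\Big(\rho^{-1}(w_r-w),\ \ \rho^{-\kappa}(J_r-\mathrm{Id}),\ \ \rho^{-1}\!\int_s^rf(w_q)\,dz_q\Big).$$
*Define $\tilde Q$ in the same way from $\tilde w$ and $\tilde z$. If $\rho$ is small enough, depending on $A$, then on $[s,t]$*
$$|Q|+|\tilde Q|\le C_A,\qquad|Q-\tilde Q|\le C_A\min\{1,|w-\tilde w|+\varepsilon\}.$$

*Proof.* Let $\chi$ be a smooth compactly supported map on matrices that equals the identity map on the unit ball. Consider the equation driven by $z/\rho$, started at $0$, with vector fields
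$$\mathcal V^w(q,M,e)=\Big(W(w+\rho q),\ \ \rho^{1-\kappa}DW(w+\rho q)\big(\mathrm{Id}+\chi(\rho^\kappa M)\big),\ \ f(w+\rho q)\Big).$$
By the definition of $\|\cdot\|_\rho$,
$$\|\mathcal V^w\|_{C^{N+1}}\le C_A,\qquad\|\mathcal V^w-\mathcal V^{\tilde w}\|_{C^{N+1}}\le C_A|w-\tilde w|.$$
The pair $(z/\rho,\tilde z/\rho)$ is $\varepsilon$-controlled by $\tau/\rho^p$. The quoted theorem therefore gives the asserted bounds for the solutions of these equations. For small $\rho$ we have $|\rho^\kappa M|\le C_A\rho^\kappa<1$ along them. So the cutoff is inactive, and the solutions are $Q$ and $\tilde Q$. ∎

### 3.3 One step

For a smooth Hamiltonian $G=(G_i)$, consider the doubled equation
$$\partial_r\Phi=G(x,D_x\Phi)\dot z-G(y,-D_y\Phi)\dot{\tilde z},\qquad\Phi(s,\cdot)=\phi. \tag{8}$$

**Lemma 6.** *There are $\rho_1\in(0,1]$ and $C_1$ with the following property. Let $\rho/2\le\rho'\le\rho\le\rho_1$ and $\tau(t)-\tau(s)\le\rho^p$. Let $G$ be a convex combination of $H^\rho$ and $H^{\rho'}$, and let $\phi$ be smooth and admissible. Then the method of characteristics solves (8) on $[s,t]\times\mathbb R^{2n}$. The solution $\Phi_r$ is smooth in space and depends smoothly on parameters. Denote it by $E^\rho_{s,r}\phi$ when $G=H^\rho$, and by $E^{\rho'}_{s,r}\phi$ when $G=H^{\rho'}$. Then:*

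*(a) $[\Phi_r-\psi]\le[\phi-\psi]+C_1\rho^\kappa$.*

*(b) $|E^\rho_{s,r}\phi-E^{\rho'}_{s,r}\phi|\le C_1\rho^\gamma\psi$.*

*(c) If $\phi$ depends smoothly on $\lambda$, and $\partial_\lambda\phi\ge c\psi$ with $0\le c\le1$, then $\partial_\lambda\Phi_r\ge(c-C_1\rho)\psi$.*

*Proof.* With $\xi=D_x\Phi$ and $\eta=-D_y\Phi$, the characteristics decouple:
$$(\dot x,\dot\xi)=(-D_\xi G,D_xG)(x,\xi)\,\dot z,\qquad(\dot y,\dot\eta)=(-D_\xi G,D_xG)(y,\eta)\,\dot{\tilde z}.$$
They exist globally, since these vector fields grow at most linearly. Along them, the value of $\Phi$ has derivative
$$(G-\xi\cdot D_\xi G)(x,\xi)\,\dot z-(G-\eta\cdot D_\xi G)(y,\eta)\,\dot{\tilde z}.$$

*Rescaling.* Fix a starting point $(x,y)$, and freeze $\ell$ and $\mu$ at their values there. Put
$$w=(x,\xi/\mu),\qquad\tilde w=(y,\eta/\mu),\qquad g(x,\pi)=\mu^{-1}G(x,\mu\pi).$$
Then $w$ and $\tilde w$ follow the vector fields $W=(-D_\pi g,D_xg)$. By (4), at the starting time
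$$\min\{1,|w-\tilde w|+\varepsilon\}\le2\ell.$$

Multiply $g$ by a fixed smooth function of $\langle\mu\pi\rangle/\mu=(\mu^{-2}+|\pi|^2)^{1/2}$ that is compactly supported in $(0,\infty)$ and equals $1$ on $[1/(2C_0),2C_0]$. After this cutoff, $\|g\|_{C^k}\le C_k|G|_k$, and $\pi$ is bounded on the support of $g$. For $k\ge1$, (7) gives
$$\rho^{k-1}|G|_{k+1}\le C_k,\qquad\rho^{k-\kappa}|G|_{k+2}\le C_k.$$
Hence Lemma 5 applies to $W$ and $f=g-\pi\cdot D_\pi g$, with $A\le C$. The trajectories move by $O(\rho)$, so by (4) they do not meet the cutoff when $\rho_1$ is small.

*Existence and (a).* Use the frozen coordinates
$$U=\Big(y,\frac{x-y}\ell\Big),\qquad\Pi=\Big(\frac{\xi-\eta}{\mu\ell},\frac\xi\mu\Big).$$
Initially $\Pi$ is the $U$-gradient of $\phi/(\mu\ell)$. We have $(U,\Pi)=L(w,\tilde w)$ for a linear map $L$ with
$$|L(v,\tilde v)|\asymp|\tilde v|+\ell^{-1}|v-\tilde v|.$$
By Lemma 5, the quantities $U$, $\Pi$ and $\Phi/(\mu\ell)$ all change by $O(\rho)$ along the characteristic.

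The same lemma gives $|J-\mathrm{Id}|+|\tilde J-\mathrm{Id}|\le C\rho^\kappa$ and $|J-\tilde J|\le C\rho^\kappa\ell$. Since
$$(J-\mathrm{Id})v-(\tilde J-\mathrm{Id})\tilde v=(J-\mathrm{Id})(v-\tilde v)+(J-\tilde J)\tilde v,$$
the differential of the characteristic flow in the coordinates $(U,\Pi)$ is $\mathrm{Id}+O(\rho^\kappa)$.

Let $M$ be the $U$-Hessian of $\phi/(\mu\ell)$ at the starting point, so that $|M|\le C$. A tangent vector $(v,Mv)$ to the graph of the gradient is carried to
$$\big((\mathrm{Id}+O(\rho^\kappa))v,\ (M+O(\rho^\kappa))v\big). \tag{9}$$
For small $\rho_1$, the map $(x,y)\mapsto(x_r,y_r)$ is therefore a local diffeomorphism at every point. It is at bounded distance from the identity, hence proper, hence a diffeomorphism of $\mathbb R^{2n}$. So the method of characteristics gives a solution on all of $\mathbb R^{2n}$. By the inverse function theorem it is smooth in space and in parameters. It and these derivatives are $C^1$ in time wherever the signals are.

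By (9), the $U$-Hessian of $\Phi_r/(\mu\ell)$ at $(x_r,y_r)$ is $M+O(\rho^\kappa)$. By (3), the $U$-derivatives of $\psi/(\mu\ell)$ of order at most two change by $O(\rho)$ between the two ends of the characteristic. Replacing the frozen weights by the weights at $(x_r,y_r)$ costs a factor $1+O(\rho)$. Every point is the end of a characteristic, so
$$[\Phi_r-\psi]\le(1+C\rho)\big([\phi-\psi]+C\rho^\kappa\big).$$
This proves (a).

*(b).* Take $G=H^\rho+\lambda P$, where $P=H^{\rho'}-H^\rho$ and $0\le\lambda\le1$. Differentiating (8) in $\lambda$ and integrating along a characteristic gives
$$(\partial_\lambda\Phi_r)(x_r,y_r)=\int_s^rP(x_q,\xi_q)\,dz_q-\int_s^rP(y_q,\eta_q)\,d\tilde z_q.$$
By (7), the function $f=\rho^{1-\gamma}\mu^{-1}P(x,\mu\pi)$, cut off as before, satisfies $\|f\|_\rho\le C$. Lemma 5 bounds the right-hand side by $C\rho^{\gamma-1}\mu\cdot\rho\ell\le C\rho^\gamma\psi(x_r-y_r)$. Thus $|\partial_\lambda\Phi_r|\le C\rho^\gamma\psi$ everywhere. Integrate in $\lambda$.

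*(c).* In this case $\partial_\lambda\Phi$ is constant along characteristics, while $\psi$ changes by a factor $1+O(\rho)$. ∎

### 3.4 The dyadic construction

Let $\rho_0\le\rho_1$, and put $\varrho^{(k)}=2^{-k/p}\rho_0$ for $k\ge0$. Bisect $[s,t]$ repeatedly with respect to $\tau$. A dyadic interval $\Delta=[a,b]$ of level $k$ satisfies $\tau(b)-\tau(a)\le(\varrho^{(k)})^p$. For such an interval write
$$E^{(k)}_{a,r}=E^{\varrho^{(k)}}_{a,r},\qquad E_\Delta=E^{(k)}_{a,b}.$$

**Step 1: definition.** For a dyadic point $b\in(s,t)$, let $\Delta(b)=[a,b]$ be the largest dyadic interval with right endpoint $b$. It is the left half of its parent. Hence either $a=s$, or $\Delta(a)$ has strictly smaller level than $\Delta(b)$. For $\lambda\in[1,1+\delta]$, define recursively
$$\phi^\lambda_s=\lambda\psi,\qquad\phi^\lambda_b=E_{\Delta(b)}\phi^\lambda_a.$$
Fix a finest level $k_*$, to be chosen in Step 3. On each interval $[a,b]$ of level $k_*$, put
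$$\Phi^\lambda_r=E^{(k_*)}_{a,r}\phi^\lambda_a\qquad(a\le r<b).$$
At $r=t$ use the left limit.

Each of these functions is obtained from $\lambda\psi$ by at most one step of each level, followed by at most one further step of level $k_*$. Choose $\rho_0$ so small that
$$2C_1\sum_{k\ge0}(\varrho^{(k)})^\kappa\le\theta/2.$$
By induction, Lemma 6(a) shows that all steps are defined and that all the resulting functions are admissible. Lemma 6(c) gives
$$\partial_\lambda\Phi^\lambda_r\ge\psi/2. \tag{10}$$
These statements also hold for left limits in $r$.

**Step 2: the jumps.** Let $b$ be an interior point of the grid of level $k_*$, and let $k$ be the level of $\Delta(b)$. For $k\le j\le k_*$, let $[a_j,b]$ be the dyadic interval of level $j$ ending at $b$. Put
$$\Gamma_j=E^{(j)}_{a_j,b}\,\phi^\lambda_{a_j}.$$
Then $\Gamma_k=\Phi^\lambda_b$ and $\Gamma_{k_*}=\Phi^\lambda_{b-}$.

For $j<k_*$, the point $a_{j+1}$ bisects $[a_j,b]$, so $\Delta(a_{j+1})=[a_j,a_{j+1}]$. The flow property of the characteristics gives
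$$\Gamma_{j+1}=E^{(j+1)}_{a_{j+1},b}\,E^{(j+1)}_{a_j,a_{j+1}}\,\phi^\lambda_{a_j}=E^{(j+1)}_{a_j,b}\,\phi^\lambda_{a_j}.$$
Lemma 6(b), with $\rho=\varrho^{(j)}$ and $\rho'=\varrho^{(j+1)}$, yields $|\Gamma_{j+1}-\Gamma_j|\le C_1(\varrho^{(j)})^\gamma\psi$. Therefore
$$|\Phi^\lambda_b-\Phi^\lambda_{b-}|\le e_b\psi,\qquad e_b=C_1\sum_{k\le j<k_*}(\varrho^{(j)})^\gamma. \tag{11}$$
Each dyadic interval contributes to at most one $e_b$. Since $\gamma>p$,
$$\sum_be_b\le C_1\rho_0^\gamma\sum_{j\ge0}2^{j(1-\gamma/p)}\le C\rho_0^\gamma, \tag{12}$$
uniformly in $k_*$.

**Step 3: absorbing the errors.** Between grid points, $\Phi^\lambda$ solves (8) with $H$ mollified at scale $\varrho^{(k_*)}$. By (4), (7) and $\mu\le\psi/\varepsilon$, replacing this Hamiltonian by $H$ changes the right-hand side by at most
$$C(\varrho^{(k_*)})^\gamma\,\varepsilon^{-1}\big(\|\dot z\|_\infty+\|\dot{\tilde z}\|_\infty\big)\psi.$$
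Choose $k_*$ so large that this is at most $\psi$. This choice depends on $\varepsilon$ and on the signals, but none of the preceding bounds depends on $k_*$.

Now set
$$\lambda(r)=1+2(\Lambda+1)(r-s)+2\sum_{b\le r}e_b,\qquad\Phi(r,\cdot)=\Phi_r^{\lambda(r)}.$$
By (12) and $t-s\le\rho_0^p$, we have $\lambda(r)\le1+\delta$ once $\rho_0=\rho_0(\Lambda)$ is small. Thus $\Phi$ is admissible, and $\Phi(s,\cdot)=\psi$.

Between grid points, (10) gives $\lambda'(r)\,\partial_\lambda\Phi^\lambda_r\ge(\Lambda+1)\psi$, which proves (6). At a grid point, (10) and (11) give
$$\Phi_b^{\lambda(b)}\ge\Phi_b^{\lambda(b-)}+e_b\psi\ge\Phi_{b-}^{\lambda(b-)}.$$
Adding the break points of $\dot z$ and $\dot{\tilde z}$ to the grid completes the proof of Proposition 4. ∎

## 4. Doubling the variables

### 4.1 The singularity at zero gradient

In case (A), put $\bar H=H$ and $\Theta(q)=q$.

In case (B), put $\bar H=(1-\chi_0(\xi))H$. This Hamiltonian satisfies (A) and equals $H$ for $|\xi|\ge2$. There is a constant $A_0$ such that, for admissible $\Phi$,
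$$\Phi\ge A_0\varepsilon\quad\Longrightarrow\quad|D_x\Phi|\ge2\ \text{ and }\ |D_y\Phi|\ge2. \tag{13}$$
Indeed, if one of the gradients is smaller than $2$, then $\mu\le C$ by (4). Then $|h|\le C\varepsilon$ by (3), and so $\psi=\mu\ell\le C\varepsilon$.

Still in case (B), take a smooth convex $\Theta_1$ with $\Theta_1=0$ on $(-\infty,A_0]$ and $\Theta_1'=1$ on $[A_0+1,\infty)$. Put $\Theta(q)=\varepsilon\Theta_1(q/\varepsilon)$.

In both cases $0\le\Theta'\le1$, and $q-C\varepsilon\le\Theta(q)\le q$ for $q\ge0$.

Let $\Phi$ be admissible and satisfy (6) with $\bar H$ in place of $H$. Put $\Psi=\Theta(\Phi)$, and from now on write $\xi=D_x\Psi$ and $\eta=-D_y\Psi$. Then
$$\partial_r\Psi\ge H(x,\xi)\dot z-H(y,\eta)\dot{\tilde z}+\Lambda(\psi-C_2\varepsilon), \tag{14}$$
$$1+|\xi|+|\eta|\le C\mu,\qquad|\xi-\eta|\le C\ell(\nu+|\xi|+|\eta|),\qquad\Psi\text{ satisfies (5)}. \tag{15}$$

In case (A) this is immediate from (4)–(6). In case (B), note that $\psi\le C_2\varepsilon$ wherever $\Theta'(\Phi)\ne1$ or $\Theta''(\Phi)\neq0$. Then (14) follows from (13) and the homogeneity of $H$. The gradient bounds follow from (4) and (13). The additional term in the Hessian is
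$$\Theta''(\Phi)\big(D\Phi\cdot(a,b)\big)^2\le\frac C\varepsilon\,\mu^2\big(|a-b|^2+\ell^2|b|^2\big).$$
It obeys (5), because it vanishes unless $\mu\ell\le C_2\varepsilon$.

### 4.2 The comparison argument

**Lemma 7.** *For every $\sigma>0$ there is $\Lambda$, independent of $\varepsilon$ and of the signals, with the following property. If $\omega$ is linear, $\sigma=0$ is also allowed.*

*Let $z,\tilde z$ be $C^1$ on $[s,t]$. Let $\Phi\in C^{1,2}([s,t]\times\mathbb R^{2n})$ be admissible at each time and satisfy (6) with $\bar H$. On $[s,t)\times\mathbb R^n$, let $u$ be a bounded upper semicontinuous subsolution for $z$, and let $v$ be a bounded lower semicontinuous supersolution for $\tilde z$. Then*
$$M(r)=\sup_{x,y}\big[u(r,x)-v(r,y)-\Psi(r,x,y)\big]$$
*satisfies $M(r)\le M(s)+(\sigma+C_2\Lambda\varepsilon)(r-s)$ for $s\le r<t$.*

*Proof.* By concavity, choose $\Lambda$ with $\omega(C_3q)\le\sigma+\Lambda q$ for all $q\ge0$. Here $C_3$ is a constant fixed below, which depends only on the constants in (3) and (15).

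Suppose the conclusion fails. Then $M(r_0)>M(s)+c(r_0-s)$ for some $r_0$ and some $c>\sigma+C_2\Lambda\varepsilon$. For small $\beta>0$, the function
$$u(r,x)-v(r,y)-\Psi(r,x,y)-c(r-s)-\beta\Big(\langle x\rangle+\langle y\rangle+\frac1{t-r}\Big)$$
attains a maximum larger than $M(s)$, at a point with $s<r<t$. Since $\Psi\ge\psi/2-C\varepsilon$, the difference $x-y$ stays bounded as $\beta\to0$. Hence $\Phi$, $\Psi$ and their first two space derivatives stay bounded at these points.

Apply the parabolic theorem on sums [4, Theorem 8.3] to $u-\beta\langle x\rangle$ and $v+\beta\langle y\rangle$. Its boundedness hypothesis follows from (F1). Choose its parameter $\iota>0$ independent of $\beta$ and so small that $\iota\|D^2\Psi\|^2\le\varepsilon\le\mu\ell$. We obtain matrices $X,Y$, bounded as $\beta\to0$, with
$$\begin{pmatrix}X&0\\0&-Y\end{pmatrix}\le D^2\Psi+\iota(D^2\Psi)^2. \tag{16}$$
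Subtract the two viscosity inequalities. By (14) and the Lipschitz continuity of $H$ in $\xi$,
$$c+\Lambda(\psi-C_2\varepsilon)\le F^*\big(r,x,\xi+o(1),X+o(1)\big)-F_*\big(r,y,\eta+o(1),Y+o(1)\big)+o(1) \tag{17}$$
as $\beta\to0$.

Pass to a subsequence along which the value of $\Phi$ converges to some $q_*$. We claim that the right-hand side of (17) is at most $\omega(C_3\psi)+o(1)$.

Suppose first that $\Theta'(q_*)>0$, which always holds in case (A). In case (B), $\xi$ and $\eta$ then stay away from zero by (13). By (F2), the right-hand side of (17) equals
$$F(r,x,\xi,X)-F(r,y,\eta,Y)+o(1).$$
By (15) and (16), condition (F3) applies with $(C\ell,C^2\mu)$ in place of $(\ell,\mu)$, for a large constant $C$. This proves the claim with $C_3\ge C^3$.

Suppose next that $\Theta'(q_*)=0$. Then $\Theta''(q_*)=0$, since $\Theta'\ge0$. So $D\Psi\to0$ and $D^2\Psi\to0$, and (16) gives $X\le o(1)\mathrm{Id}$ and $Y\ge-o(1)\mathrm{Id}$. By (F1) and (F2), the right-hand side of (17) is at most $F_0(r,x)-F_0(r,y)+o(1)$. Applying (F3) with zero matrices and equal gradients tending to zero gives
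$$F_0(r,x)-F_0(r,y)\le\omega(2\ell)\le\omega(C_3\psi)$$
for $C_3$ large. This proves the claim.

The claim and (17) give $c\le\sigma+C_2\Lambda\varepsilon$, a contradiction. ∎

### 4.3 Iteration

Put
$$M_\varepsilon(r)=\sup_{x,y}\big[u(r,x)-v(r,y)-\psi_\varepsilon(x-y)\big].$$
If $\Phi(s,\cdot)=\psi_\varepsilon$, then $\Psi(s,\cdot)\ge\psi_\varepsilon-C\varepsilon$. At later times, $\Psi\le2\psi_\varepsilon\le\psi_{\varepsilon/2}+2\varepsilon$. The conclusion of Lemma 7 therefore implies
$$M_{\varepsilon/2}(r)\le M_\varepsilon(s)+\sigma(r-s)+C(1+\Lambda T)\varepsilon. \tag{18}$$

Suppose that (18) holds on each of $k$ consecutive intervals covering the time interval, with the parameters $\varepsilon,\varepsilon/2,\dots,2^{1-k}\varepsilon$ in turn. Since $\psi_{2^{-j}\varepsilon}\le2^j\psi_\varepsilon$ and $\varepsilon\le\psi_\varepsilon$, we obtain
$$u(t,x)-v(t,y)\le M_\varepsilon(0)+\sigma T+K\psi_\varepsilon(x-y),\qquad K=2^k+2C(1+\Lambda T). \tag{19}$$

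If $u(0,\cdot)\le u_0$ and $v(0,\cdot)\ge v_0$, and $u_0$ has a bounded modulus of continuity $\omega_0$, then (3) gives
$$M_\varepsilon(0)\le\sup(u_0-v_0)+\Omega(\varepsilon),\qquad\Omega(\varepsilon)=\sup_{q\ge0}\Big(\omega_0(q)-\frac{q^2}{2\varepsilon}\Big). \tag{20}$$
Note that $\Omega(\varepsilon)\to0$ as $\varepsilon\to0$.

## 5. Proof of Theorem 1

### Regular signals

It suffices to treat $z\in C^1$, since we can solve successively between break points. Take $\tilde z=z$. We have
$$|\bar H(x,\xi)-\bar H(y,\xi)|\le C\langle\xi\rangle\min\{1,|x-y|\}.$$
Hence, with $L=\Lambda+C\|\dot z\|_\infty+1$, the function $\Phi=(1+L(r-s))\psi$ is admissible and satisfies (6) for $0\le r-s\le\delta/L$.

Apply Lemma 7 and iterate with steps of length $\delta/(2L)$. This gives (19) on $[0,T)$ for bounded semicontinuous sub- and supersolutions, with $K$ depending on $\sigma$ and $\|\dot z\|_\infty$ but not on $\varepsilon$. Take $x=y$, and let $\varepsilon\to0$ and then $\sigma\to0$. By (20), this proves the comparison principle
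$$u-v\le\sup(u_0-v_0).$$

If $u_0$ has two bounded continuous derivatives, then $u_0\pm C(u_0,z)t$ are a super- and a subsolution. Perron's method ([4, §4], [11, §2.4]) gives a bounded continuous solution between them. Uniform approximation and comparison then give a solution for every $u_0\in\mathrm{BUC}$.

Estimate (19) with $v=u$ gives a modulus of continuity in space. The same barriers, started at time $s$ from mollifications of $u(s,\cdot)$, give a modulus in time. Both moduli depend only on the equation, $z$ and $\omega_0$. In particular $u$ extends to an element of $\mathrm{BUC}([0,T]\times\mathbb R^n)$.

### The rough path estimate

Let $z,\tilde z$ be regular, with $\varrho_p(\mathbf z,0)\le R$ and $\varrho_p(\tilde{\mathbf z},0)\le R$. Put $\varrho=\varrho_p(\mathbf z,\tilde{\mathbf z})$. For a two-parameter function $A$, let $\mathrm v_m(A;t)$ be the supremum of $\sum_j|A_{t_j,t_{j+1}}|^{p/m}$ over partitions of $[0,t]$. Define
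$$\tau(t)=t+\sum_{m=1}^N\Big(\mathrm v_m(\mathbf z^m;t)+\mathrm v_m(\tilde{\mathbf z}^m;t)+\varrho^{-p/m}\,\mathrm v_m(\mathbf z^m-\tilde{\mathbf z}^m;t)\Big),$$
omitting the last term if $\varrho=0$.

The iterated integrals of regular signals are Lipschitz in $(s,t)$ and vanish on the diagonal, so $\tau$ is continuous. Moreover $\tau(T)\le C(R,T)$, and the pair is $\varepsilon$-controlled by $\tau$ for every $\varepsilon\in(0,1]$ with $\varepsilon\ge\varrho$.

Given $\sigma$, take $\Lambda$ from Lemma 7, and then take $\rho_0$ from Proposition 4 applied to $\bar H$. Split $[0,T]$ into $k=k(R,T,\sigma)$ intervals of $\tau$-length at most $\rho_0^p$.

Let $u=S(z,u_0)$ and $v=S(\tilde z,v_0)$. On each of the $k$ intervals, apply Lemma 7 to the successive pieces of the function given by Proposition 4. By continuity, the estimate extends to the right endpoint of each piece. The jumps of $\Phi$ are upward and $\Theta$ is nondecreasing, so the jumps can only decrease $M$. Hence (18) holds on the whole interval whenever $\varepsilon\ge\varrho$.

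Since $K\ge2^k$, (19) and (20) now give a constant $K=K(R,T,\sigma)$ such that
$$\boxed{\,u(t,x)-v(t,y)\le\sup(u_0-v_0)+\Omega(\varepsilon)+\sigma T+K\psi_\varepsilon(x-y)\,} \tag{21}$$
whenever $0<\varepsilon\le1$ and $K\varrho\le\varepsilon$. If $\omega$ is linear, we may take $\sigma=0$.

### Parts 1 and 2

Take $v_0=u_0$ and $x=y$ in (21), and also exchange the two signals. This gives
$$\|S(z,u_0)-S(\tilde z,u_0)\|_\infty\le\Omega(\varepsilon)+\sigma T+K\varepsilon\qquad\text{if }\varrho\le\varepsilon/K.$$
Choose first $\sigma$ and then $\varepsilon$ small. We see that $S(\cdot,u_0)$ is uniformly continuous on bounded sets of regular signals, uniformly over data with a common bounded modulus $\omega_0$. Part 1 follows by density and completeness. Part 2 is the limit of the comparison principle for regular signals.

### Part 3

Fix $\beta>0$ and a compact set. Let $A=\sup_k\|u_0^k-u_0\|_\infty$ and $g_j(x)=A\min\{1,(|x|-j)_+\}$. The data $u_0$ and $u_0\pm g_j$ have a common bounded modulus. By the uniformity just proved, there is a regular $z^*$ such that, for all these data $w$ and all large $k$,
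$$\|S(\mathbf z,w)-S(z^*,w)\|_\infty\le\beta,\qquad\|S(\mathbf z^k,w)-S(z^*,w)\|_\infty\le\beta.$$

The functions $S(z^*,u_0\pm g_j)$ are uniformly bounded and have a common modulus of continuity. By the Arzelà–Ascoli theorem, stability of viscosity solutions and uniqueness, they converge locally uniformly to $S(z^*,u_0)$ as $j\to\infty$. Fix $j$ so that the error on the compact set is at most $\beta$.

For large $k$ we have $|u_0^k-u_0|\le\beta+g_j$. Part 2 then gives $|S(\mathbf z^k,u_0^k)-S(\mathbf z,u_0)|\le4\beta$ on the compact set.

### Part 4

By density, we may assume that the signals are regular. Take $\sigma=0$, and note that $\Omega(\varepsilon)\le\mathrm{Lip}(u_0)^2\varepsilon/2$. Put $\varepsilon=K\varrho+|x-y|$. The case $\varepsilon=0$ is trivial. If $0<\varepsilon\le1$, then $\psi_\varepsilon(x-y)\le2\varepsilon$, and (21) gives the assertion.

For $\varepsilon>1$ it suffices to bound the solutions in terms of $R$ and $\|u_0\|_\infty$. The pair $(z,0)$ is $1$-controlled by $\tau$. On each of the $k$ intervals $[s,t]$ above, the function $v=\sup u(s,\cdot)+C(r-s)$ is a supersolution for the zero signal. Thus (18) with parameter $1$ gives
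$$\sup u(r,\cdot)\le\sup u(s,\cdot)+C(T)\qquad(s\le r\le t).$$
The pair $(0,z)$ gives the corresponding lower bound. Hence $\|u\|_\infty\le\|u_0\|_\infty+kC(T)$. ∎

## 6. Proofs of Corollary 2 and Proposition 3

### Proof of Corollary 2

Let $\mathbf B$ be the Stratonovich lift of $B$. Friz and Riedel [9] proved that $\varrho_p(\mathbf B^k,\mathbf B)=O(k^{-\beta})$ almost surely, for every $p>2$ and $\beta<\frac12-\frac1p$. The convergence and the rate follow from parts 1 and 4 of Theorem 1, with $p<\gamma$ close to $\gamma$.

For regular signals, equation (2) is geometric. Hence $S(z,\vartheta\circ u_0)=\vartheta\circ S(z,u_0)$ for every continuous nondecreasing $\vartheta$ [11, §4.2]. This identity passes to uniform limits.

Let $u_0,v_0$ be negative constants outside a ball and have the same sign at every point. By compactness, there are continuous nondecreasing $\vartheta_\pm$ with $\vartheta_\pm(0)=0$ and
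$$\vartheta_-(v_0)\le u_0\le\vartheta_+(v_0).$$
By part 2 of Theorem 1, these inequalities persist for the solutions. So $u>0$ implies $v>0$, and $u<0$ implies $v<0$. Exchanging $u$ and $v$ finishes the proof. ∎

### Proof of Proposition 3

The construction follows the idea of Davie's nonuniqueness examples [5]. Increasing $\gamma$ slightly, we may assume that it is not an integer.

**A loop.** By Chow's theorem [10, Theorem 7.28], there is a piecewise linear path $\zeta$ in $\mathbb R^2$, starting at $0$, whose signature up to level $N+1$ is $\exp(-\mathrm{ad}_{e_1}^Ne_2/N!)$. Thus $\zeta$ is a loop, its iterated integrals of levels $1,\dots,N$ vanish, and
$$\int(\zeta^1)^N\,d\zeta^2=-1.$$

**The vector fields.** Choose $g\in C_c^\infty(\mathbb R)$ with $g(a)=a^N$ on the range of $\zeta^1$. Put
$$f(x)=x_2^\gamma\, g(x_1/x_2)\quad(x_2>0),\qquad f(x)=0\quad(x_2\le0).$$
This function is homogeneous of degree $\gamma$ and smooth away from the origin. After a smooth cutoff outside the unit ball, it belongs to $C^\gamma$. Let $V_1=(1,0)$, $V_2=(0,f)$ and $H_i=-V_i(x)\cdot\xi$. Solutions of (1) with $F=0$ are constant along the trajectories of $\dot x=V(x)\dot z$.

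**The signals.** For small $r>0$, consider the trajectory driven by $r\zeta$ and started at $(0,r)$. It is $(r\zeta^1,rq)$, where $dq=r^\gamma f(\zeta^1,q)\,d\zeta^2$, $q_0=1$, and $f$ is the homogeneous function before cutoff. It therefore ends at $(0,r')$, where
$$r'=r\big(1-r^\gamma+O(r^{2\gamma})\big).$$
Iterating from a small $r_0$ gives $r_j\downarrow0$ with $r_{j+1}^{-\gamma}-r_j^{-\gamma}\to\gamma$. Hence $\sum_jr_j^{p'}<\infty$ for every $p'>\gamma$.

Let $z^k$ run through the loop $r_j\zeta$ on $[T(1-2^{-j}),T(1-2^{-j-1})]$ for $0\le j<k$, and vanish afterwards. The step-$N$ lifts return to the identity after each loop. Consequently they converge uniformly, and for $\gamma<p'<p$ their $p'$-variations are bounded by $C(\sum_jr_j^{p'})^{1/p'}$. By interpolation, $(z^k)$ is Cauchy for $\varrho_p$.

**Failure of convergence.** The trajectory from $(0,r_0)$ ends at $(0,r_k)$. The trajectory from the origin stays on $\{x_2=0\}$ and returns to the origin. So $u^k=S(z^k,u_0)$ satisfies
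$$u^k(T,(0,r_k))=u_0(0,r_0),\qquad u^k(T,(0,0))=u_0(0,0).$$
Choose a smooth compactly supported $u_0$ for which these two values differ. Since $r_k\to0$, no subsequence of $(u^k)$ converges locally uniformly. ∎
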